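\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Poisson Statistics for Multi-Frequency Operators]
{Poisson Level Statistics for Multi-Frequency Quasi-Periodic Schr\"odinger Operators}
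\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalue spacings of a quasi-periodic Schr\"odinger operator on $\Z$, with two or more frequencies and a typical real analytic potential, almost surely obey the Poisson law wherever the Lyapunov exponent is positive. For one frequency the statement is false. The proof relies on a transversality property of any number of localized eigenvalues, which takes the place of independence.
\end{abstract}

\maketitle\tableofcontents

\section{Introduction}

In \cite{CS89}, Chulaevsky and Sinai predicted that a large quasi-periodic potential with two frequencies can produce a spectrum which is an interval. This is what one sees for a random potential, whereas one frequency typically gives a Cantor set. Goldstein, Schlag and Voda confirmed the prediction for a class of analytic potentials \cite{GSV19}. In preparation they established finite volume localization and separation of eigenvalues \cite{GSV16b}, and a Cartan estimate for maps in $\mathbb{C}^2$ \cite{GSV16a}. The purpose of that estimate is to exploit a transversality property of generic potentials: two resonances occur together only near a zero-dimensional set of phases.

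We start from this transversality picture and ask how far the resemblance to random operators goes. The standard test is the distribution of the eigenvalues on the scale of their mean spacing. For random operators in the localized regime it is Poisson, by the work of Molchanov \cite{Mol81} and Minami \cite{Min96}; see \cite{GK14} for the spacing distribution and \cite{Han26} for singular one-dimensional models. For analytic quasi-periodic potentials there are lower bounds on the gaps between eigenvalues \cite{GS08,GSV16b}, but these concern scales far below the mean spacing. Chulaevsky \cite{Chu22} proved Minami-type estimates for a class of discontinuous quasi-periodic potentials, with a non-optimal dependence on the volume. For the one-frequency cosine potential, the study \cite{YW24} indicates that the spacings are not Poisson. To our knowledge, Poisson statistics has not been established for any class of analytic quasi-periodic potentials.

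Two things stand in the way of the usual argument: (i) distant parts of the potential are not independent, since the whole sequence is determined by one point of the torus; (ii) an analytic function cannot be perturbed locally, and no Minami estimate with the correct volume dependence is available. We show that with at least two frequencies the Poisson law nevertheless holds.

To state the results we fix some notation. Let $\T=\R/\Z$, and let $\|\cdot\|$ be the distance to the origin on $\T$ or $\T^d$. For a real function $V$ on $\T^d$ and $x,\omega\in\T^d$ consider
\[
 [H(x)\psi](n)=-\psi(n+1)-\psi(n-1)+V(x+n\omega)\psi(n),\qquad \psi\in\ell^2(\Z).
\]
Let $H_N(x)$ be the Dirichlet restriction to $[1,N]$, with eigenvalues $E_1<\dots<E_N$. We write $L(E)$ for the Lyapunov exponent and $k(E)$ for the integrated density of states. The associated measure is also denoted by $k$.

\begin{defi}\label{def:main}
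(1) Let $e_m(x)=\cos(2\pi m\cdot x)+\sin(2\pi m\cdot x)$, $m\in\Z^d$. These functions form an orthonormal basis of $L^2(\T^d)$. Fix any real analytic function $V_0$ on $\T^d$, and numbers $a_m$ such that
\[
 C_0^{-1}\exp(-|m|^{C_0})\le a_m\le C_0\exp(-|m|/C_0)
\]
for some $C_0\ge1$. We consider the real analytic potentials
\begin{equation}\label{eq:family}
 V_\xi=V_0+\sum_{m\in\Z^d}a_m\xi_me_m,\qquad \xi\in\Omega=[-1,1]^{\Z^d}.
\end{equation}
The compact space $\Omega$ carries the product $\PP$ of the uniform distributions.

(2) We say that $V$ is \emph{localized} on an open interval $I$ if, for almost every $x$, the spectral subspace of $H(x)$ for $I$ is spanned by exponentially decaying eigenfunctions.

(3) The \emph{unfolded spacings} are $s_j=N\,(k(E_{j+1})-k(E_j))$, $1\le j<N$. For an interval $I$ and $s>0$ we put
\[
 P_N(I,s)=\frac{\#\{j<N: E_j\in I,\ s_j>s\}}{\#\{j: E_j\in I\}}.
\]
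\end{defi}

From now on the potential is $V_\xi$, and its dependence on $\xi$ is mostly suppressed in $H$, $L$ and $k$.

\begin{mainthm}\label{thm:A}
Let $d\ge2$. For almost every $(\omega,\xi,x)$ the following holds. If $I$ is a compact interval on which $L>0$, and $k(I)>0$, then
\[
 \lim_{N\to\infty}P_N(I,s)=e^{-s}\qquad\text{for all }s>0.
\]
\end{mainthm}

\begin{remark}
The limit is taken along all $N$, for a fixed potential, frequency and phase. There is no largeness assumption. Since $V_0$ is arbitrary and the $a_m$ may be as small as we like, the conclusion holds for a prevalent, and in particular dense, set of analytic potentials. If a non-constant analytic potential is multiplied by a large constant, then $L>0$ at all energies \cite{BG00,Bou05b}, so in that regime the theorem describes the whole spectrum.
\end{remark}

Theorem~\ref{thm:A} will follow from the known localization theorem and a statement at a fixed frequency. We use two arithmetic conditions:
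\begin{align}
 \|m\cdot\omega\|&\ge c|m|^{-b},&& m\in\Z^d\setminus\{0\},\quad\text{for some }b,c>0,\label{eq:DC}\\
 \|q\omega\|&\ge c|q|^{-\tau},&& q\in\Z\setminus\{0\},\quad\text{for some }c>0,\ 0<\tau<1.\label{eq:DC2}
\end{align}
For $d\ge2$ almost every $\omega$ satisfies both. For $d=1$, \eqref{eq:DC2} is impossible by Dirichlet's theorem.

\begin{mainthm}\label{thm:B}
Assume \eqref{eq:DC} and \eqref{eq:DC2}. For almost every $(\xi,x)$ the following holds. If $V_\xi$ is localized on an open interval $I$, then $k$ is absolutely continuous on $I$, and
\[
 \lim_{N\to\infty}\int_I g(E)\prod_{j=1}^N\big(1-f(N(E_j-E))\big)\,dE
 =\int_I g(E)\exp\Big(-k'(E)\int_\R f\Big)\,dE
\]
for every $g\in L^1(I)$ and every integrable Borel function $f:\R\to[0,1]$.
\end{mainthm}

The product is the generating functional of the point process $\{N(E_j-E)\}_j$. Thus Theorem~\ref{thm:B} says that the spectrum, seen from a randomly chosen energy $E$, converges to a Poisson process of intensity $k'(E)$. The last theorem shows that a condition like \eqref{eq:DC2} is necessary.

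\begin{mainthm}\label{thm:C}
Let $d\ge1$. Assume \eqref{eq:DC} and $\liminf_{q\to\infty}q\|q\omega\|=0$. There is a sequence $N_i\to\infty$ such that for almost every $(\xi,x)$ the following holds. If $V_\xi$ is localized on an open interval containing the compact interval $I$, and $k(I)>0$, then
\[
 \lim_{i\to\infty}P_{N_i}(I,s)=0\qquad\text{for all }s>0.
\]
\end{mainthm}

For $d=1$ almost every $\omega$ satisfies these hypotheses, so Theorem~\ref{thm:A} fails for one frequency. The mechanism is clustering caused by good rational approximations, as for the sequence $\alpha n^2$ in \cite{RSZ01}.

The proof of Theorem~\ref{thm:B} has four steps. (a) For almost every potential we bound the Green function at the eigenvalues. (b) We deduce that, up to a small proportion, the eigenvalues are the values $F(x+n\omega,u)$ of a smooth function of the phase and of finitely many Fourier coefficients $u$. (c) We show that these coefficients move the jets of $F$ independently at any given number of phases. (d) We prove the Poisson law for the values of such a function along an orbit. In (d), phases which are not too close are handled by (c) and equidistribution. Pairs of very close phases are rare by \eqref{eq:DC2}, and we truncate so that no larger clusters need to be estimated.

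Several of these ideas have predecessors. Varying the potential in order to control resonances goes back to Chan \cite{Cha08} and Chulaevsky \cite{Chu12}; see also \cite{CSo19}. Whitney smoothness on Cantor sets is familiar from KAM theory \cite{Pos82}. Kachkovskiy, Parnovski and Shterenberg \cite{KPS26} used the Rayleigh--Schr\"odinger series to obtain smoothness of uniformly localized eigenvalue branches. Step (d) is a relative of the Poisson limit theorems of Sinai \cite{Sin91} and Major \cite{Maj92} for lattice points near a random curve. Their curves have low regularity, whereas our potentials are analytic.

The method needs more and more Fourier coefficients as the accuracy increases. It does not give the Poisson law for an individual potential, or for the trigonometric polynomials of bounded degree considered in \cite{GSV16a}. It would be interesting to settle these cases.

\section{Localized Eigenfunctions and the Green Function}\label{sec:green}

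The following is the localization theorem of Bourgain and Goldstein \cite{BG00}. See \cite[Ch.~10]{Bou05} for general $d$, \cite[Thm.~C(b)]{GSV16b} for the formulation on an interval of energies, and \cite{Bou05b} for the continuity. We use it only to pass from Theorem~\ref{thm:B} to Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:BG}
Let $V$ be real analytic on $\T^d$. For almost every $\omega$, the function $L$ is continuous and $V$ is localized on every open interval on which $L>0$.
\end{theorem}

In Sections~\ref{sec:green}--\ref{sec:ample} we assume only \eqref{eq:DC}. It implies $\|q\omega\|\ge c|q|^{-b}$ for $q\neq0$. We recall some standard facts. The eigenvalues of $H(x)$ are simple. The function $k$ is continuous, and for every $x$
\begin{equation}\label{eq:counting}
 \sup_E\big|N^{-1}\#\{j:E_j\le E\}-k(E)\big|\to0 .
\end{equation}
We write $H(y,\xi)$ when the potential has to be displayed. Eigenfunctions are real and satisfy $\|\psi\|_2=1$. We call $\psi$ \emph{centered} if $\psi(0)>0$ and $0$ is the leftmost point where $|\psi|$ is maximal. Up to sign, each eigenfunction of $H(x)$ equals $\psi(\cdot-n)$ for a unique $n$ and a unique centered eigenfunction $\psi$ of $H(x+n\omega)$.

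Let $\chi$ be the solution of the eigenvalue equation with $\chi(0)=0$, $\chi(1)=1$. It satisfies $|\chi(n)|\le e^{C|n|}$.

\begin{defi}\label{def:AM}
For an integer $M\ge2$ let $\cA_M^0$ be the set of $(y,\xi,E,\psi)$ such that $H(y,\xi)\psi=E\psi$, $\|\psi\|_2=1$, and
\begin{gather*}
 |\psi(n)|\le Me^{-|n|/M}\quad(n\in\Z),\\
 |\psi(n)|\le\psi(0)\quad(n>0),\qquad |\psi(n)|\le(1-1/M)\psi(0)\quad(n<0).
\end{gather*}
Let $\cA_M\subset\cA_M^0$ be defined by the further condition
\begin{equation}\label{eq:tame}
 |\chi(m)\psi(n)|\le M\exp(|n|^{2/3})\qquad\text{if }0\le m\le n\text{ or }n\le m\le0 .
\end{equation}
\end{defi}

These sets are compact in $\T^d\times\Omega\times\R\times\ell^2(\Z)$ and increase with $M$. On each of them $\psi(0)$ is bounded below. Every centered, exponentially decaying eigenfunction belongs to some $\cA_M^0$.

\begin{prop}\label{prop:tame}
For almost every $(y,\xi)$, every centered, exponentially decaying eigenfunction of $H(y,\xi)$ belongs to some $\cA_M$.
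\end{prop}

\begin{proof}
Fix $y$ and $M$. For large $\ell$ put $J=\lceil(\log \ell)^2\rceil$ and $\Lambda=[J+1,\ell]$. Let $H_\Lambda$ be the restriction of $H(y,\xi)$ to $\Lambda$. Let $\Omega_\ell$ be the closed set of $\xi$ for which some $(y,\xi,E,\psi)\in\cA_M^0$ satisfies $\dist(E,\spec H_\Lambda)\le e^{-\sqrt\ell}$. We first show that $\sum_\ell\PP(\Omega_\ell)<\infty$.

Put $\phi(z)=\prod_i\cos^2(\pi z_i)\le \exp(-c\|z\|^2)$ and
\[
 W(z)=\prod_{|j|\le J}\big(1-\phi(z-y-j\omega)^{p}\big),\qquad p=\lceil J^{2b+1}\rceil .
\]
This is a trigonometric polynomial of degree at most $J^C$, and $0\le W\le1$. It vanishes at the points $y+j\omega$, $|j|\le J$, which are $cJ^{-b}$-separated. At any $z$, all factors except possibly one are at least $1-e^{-cJ}$. The remaining factor is at least $c\|z-y-j\omega\|^2$. Hence
\[
 W(y+n\omega)\ge c\ell^{-2b},\qquad n\in\Lambda .
\]
Write $W=\sum a_mw_me_m$. The lower bound on $a_m$ gives $\sum|w_m|\le\exp(J^C)$.

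Consider a line $\xi+tw$, along which the potential is $V_\xi+tW$. The ordered eigenvalues of $H_\Lambda$ satisfy $\lambda_i(t')-\lambda_i(t)\ge c\ell^{-2b}(t'-t)$ for $t<t'$. Cover the compact set of all $\psi$ occurring in $\cA_M^0$ by $C_M$ sets, in each of which $\langle\psi,\psi'\rangle\ge1/2$. Suppose that $(E,\psi)$ and $(E',\psi')$ occur in $\cA_M^0$ at the parameters $t<t'$, with $\psi,\psi'$ in the same set. Then
\[
 |E'-E|\le2(t'-t)\Big|\sum_nW(y+n\omega)\psi(n)\psi'(n)\Big|\le C_Me^{-2J/M}(t'-t).
\]
Here $e^{-2J/M}$ is much smaller than $\ell^{-2b}$. So if $|E-\lambda_i(t)|$ and $|E'-\lambda_i(t')|$ are both at most $e^{-\sqrt\ell}$, then $t'-t\le C\ell^{2b}e^{-\sqrt\ell}$. It follows that on each line the set of $t$ with $\xi+tw\in\Omega_\ell$ has measure at most $C_M\ell^{2b+1}e^{-\sqrt\ell}$.

The projection of a cube $[-1,1]^D$ along $w$ has area $2^{D-1}\sum|w_m|/|w|$. By Fubini's theorem
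\[
 \PP(\Omega_\ell)\le C_M\exp(J^C)\,\ell^{2b+1}e^{-\sqrt\ell},
\]
which is summable.

Now let $\xi$ lie in only finitely many $\Omega_\ell$, and let $(y,\xi,E,\psi)\in\cA_M^0$. For $m\ge1$ put
\begin{equation}\label{eq:g}
 g_m(j)=\chi(\min(j,m))\,\psi(\max(j,m)),\qquad j\ge0 .
\end{equation}
The Wronskian of $\chi$ and $\psi$ is constant, so $(H-E)g_m=\psi(0)\delta_m$ at all $j\ge1$. Let $1\le m\le n$ with $n$ large. Take $\ell=Kn$, where the integer $K=K(M)$ is so large that $|\chi(m)\psi(\ell+1)|\le M$. If $m\le J$, then $|g_m(n)|\le e^{CJ}$. If $m>J$, then on $\Lambda$
\[
 (H_\Lambda-E)g_m=\psi(0)\delta_m+g_m(J)\delta_{J+1}+g_m(\ell+1)\delta_\ell ,
\]
and so $|g_m(n)|\le e^{\sqrt\ell}(1+e^{CJ}+M)$. In both cases $|g_m(n)|\le\exp(n^{2/3})$ for large $n$.

The negative half-line is treated in the same way. Increasing $M$ takes care of the finitely many remaining $n$.
\end{proof}

For a Borel set $\Delta\subset\R$ define
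\[
 k_M(\Delta)=\int_{\T^d}\#\{(E,\psi):(y,\xi,E,\psi)\in\cA_M,\ E\in\Delta\}\,dy .
\]

\begin{lemma}\label{lem:dos}
We have $k_M\le k$. For almost every $\xi$, if $V_\xi$ is localized on $I$, then $k_M(\Delta)\uparrow k(\Delta)$ for all Borel sets $\Delta\subset I$.
\end{lemma}

\begin{proof}
We have $k(\Delta)=\int\langle\delta_0,1_\Delta(H(x))\delta_0\rangle\,dx$. An eigenfunction $\psi(\cdot-n)$ of $H(x)$, with $\psi$ centered and eigenvalue in $\Delta$, contributes $\psi(-n)^2$ to the integrand. Substitute $y=x+n\omega$ and use $\sum_n\psi(-n)^2=1$. This shows that the eigenfunctions coming from $\cA_M$ contribute exactly $k_M(\Delta)$. Now apply Proposition~\ref{prop:tame}.
\end{proof}

The point of \eqref{eq:tame} is that the reduced resolvent preserves exponential decay, although $E$ is not isolated in the spectrum.

\begin{lemma}\label{lem:resolvent}
Given $M$ and $\gamma>0$, there are $\gamma',C>0$ with the following property. Let $(y,\xi,E,\psi)\in\cA_M$, $h\perp\psi$, and $|h(n)|\le e^{-\gamma|n|}$. Then $(H-E)\varphi=h$ has a unique solution $\varphi\in\ell^2(\Z)$ with $\varphi\perp\psi$, and $|\varphi(n)|\le Ce^{-\gamma'|n|}$.
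\end{lemma}

\begin{proof}
With $g_m$ from \eqref{eq:g}, put $\varphi(n)=\psi(0)^{-1}\sum_{m\ge1}g_m(n)h(m)$ for $n\ge0$. Define $\varphi$ for $n\le0$ by the reflected formula. Both give $\varphi(0)=0$.

Let $\eta>0$ be small and $n>0$. By \eqref{eq:tame}, the terms with $m\ge\eta n$ contribute at most
\[
 C\sum_{m\ge\eta n}\exp\big((m/\eta)^{2/3}-\gamma m\big)\le C'e^{-\gamma\eta n/2}.
\]
The other terms contribute at most $Ce^{C\eta n-n/M}$. So $\varphi$ decays exponentially.

By construction $(H-E)\varphi-h$ is a multiple of $\delta_0$. It is orthogonal to $\psi$, and $\psi(0)\ne0$, so it vanishes. It remains to subtract a multiple of $\psi$ from $\varphi$. Uniqueness follows from the simplicity of $E$.
\end{proof}

\section{Whitney Smoothness of the Eigenvalues}\label{sec:whitney}

Fix $M$, and choose $J_M$ so that
\begin{equation}\label{eq:JM}
 \sum_{|n|>J_M}M^2e^{-2|n|/M}<\min_{\cA_M}\psi(0)^2 .
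\end{equation}

\begin{lemma}\label{lem:short}
There is $\rho_M>0$ with the following property. If $(y,\xi,E,\psi)$ and $(y+j\omega,\xi,E',\psi')$ belong to $\cA_M$, $|j|\le J_M$, and $|E-E'|\le\rho_M$, then $j=0$ and $\psi=\psi'$.
\end{lemma}

\begin{proof}
Suppose the conclusion fails for a pair. Then $\psi'$ and $\psi(\cdot+j)$ are eigenfunctions of the same operator. They are not proportional, because $\psi$ and $\psi'$ are centered. Hence they are orthogonal. If there were such pairs with $|E-E'|\to0$, compactness would give two orthogonal eigenfunctions with the same eigenvalue, which is impossible.
\end{proof}

Call a compact interval \emph{short} if it has rational endpoints and length at most $\rho_M$. Fix a short interval $I$. By Lemma~\ref{lem:short}, the set $\cA_M\cap\{E\in I\}$ projects injectively onto a compact set $Y\subset\T^d\times\Omega$. So on $Y$ the eigenvalue, which we denote by $\cE(y,\xi)$, and the eigenfunction $\psi$ are continuous functions of $(y,\xi)$. Put $Y_\xi=\{y:(y,\xi)\in Y\}$. The restriction of $k_M$ to $I$ is the image of Lebesgue measure on $Y_\xi$ under $\cE(\cdot,\xi)$.

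Let $S\subset\Z^d$ be finite, $r\ge1$, and $(y,\xi)\in Y$. For $h=(z,w)\in\R^d\times\R^S$ put $H[h]=H(y+z,\xi+w)$. This is a smooth family of bounded operators, and
\[
 H[h]=H+\sum_{0<|\alpha|\le r}h^\alpha U_\alpha+O(|h|^{r+1})
\]
with bounded multiplication operators $U_\alpha$. We define the Rayleigh--Schr\"odinger coefficients by $\cE_0=\cE(y,\xi)$, $\psi_0=\psi$, and, for $\alpha\ne0$,
\begin{gather*}
 \cE_\alpha=\sum_{0<\beta\le\alpha}\langle\psi,U_\beta\psi_{\alpha-\beta}\rangle,\\
 (H-\cE_0)\psi_\alpha=\sum_{0<\beta\le\alpha}(\cE_\beta-U_\beta)\psi_{\alpha-\beta},\qquad\psi_\alpha\perp\psi .
\end{gather*}
The right-hand side of the equation for $\psi_\alpha$ is orthogonal to $\psi$. By Lemma~\ref{lem:resolvent} and induction, each $\psi_\alpha$ exists, is unique, and decays exponentially, uniformly on $Y$. By uniqueness and compactness it is continuous on $Y$. The polynomials $\cE[h]=\sum_{|\alpha|\le r}\cE_\alpha h^\alpha$ and $\psi[h]=\sum_{|\alpha|\le r}\psi_\alpha h^\alpha$ satisfy
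\begin{equation}\label{eq:quasi}
 \big\|(H[h]-\cE[h])\psi[h]\big\|_2\le C|h|^{r+1},\qquad|h|\le1,
\end{equation}
uniformly on $Y$. For a multi-index $\alpha$ in $d$ variables define a distribution on $\T^d$ by
\begin{equation}\label{eq:T}
 T^\alpha_{y,\xi}(W)=\partial_z^\alpha\Big|_{z=0}\ \sum_{n\in\Z}\frac{\psi[z,0](n)^2}{\|\psi[z,0]\|_2^2}\,W(y+z+n\omega).
\end{equation}
It does not depend on $S$ or on $r\ge|\alpha|$.

\begin{prop}\label{prop:whitney}
Fix $S$, $r$, and the coordinates $\xi_m$ with $m\notin S$. There is $F\in C^r(\T^d\times\R^S)$ such that, whenever $(y,\xi)\in Y$ and $u=(\xi_m)_{m\in S}$,
\begin{gather}
 F(y,u)=\cE(y,\xi),\qquad \nabla_yF(y,u)=\sum_n\psi(n)^2\,\nabla V_\xi(y+n\omega),\label{eq:F1}\\
 \partial_y^\alpha\partial_{u_m}F(y,u)=a_mT^\alpha_{y,\xi}(e_m),\qquad m\in S,\ |\alpha|<r.\label{eq:F2}
\end{gather}
\end{prop}

\begin{proof}
For $p=(y,u)$ in the compact section of $Y$ under consideration, let $Q_p$ be the polynomial with $Q_p(p+h)=\cE[h]$. Let $p,p'$ be two such points at a small distance $\delta$, and let $|p''-p|\le\delta$.

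By \eqref{eq:quasi}, the operator at $p''$ has approximate eigenvectors with the approximate eigenvalues $Q_p(p'')$ and $Q_{p'}(p'')$, and errors $O(\delta^{r+1})$. Their inner product is at least $1/2$, because $\psi$ is uniformly continuous on $Y$. Self-adjointness gives $|Q_p(p'')-Q_{p'}(p'')|\le C\delta^{r+1}$. This holds on a ball of radius $\delta$, and the degrees are at most $r$, so
\[
 |\partial^\alpha(Q_p-Q_{p'})(p)|\le C\delta^{r+1-|\alpha|},\qquad|\alpha|\le r .
\]
By Whitney's extension theorem \cite{Whi34} there is $F\in C^r$ with Taylor polynomial $Q_p$ at every such $p$. This gives \eqref{eq:F1}.

The vector in \eqref{eq:quasi} is a smooth function of $h$, so its first derivatives are $O(|h|^r)$. Differentiating it in $w_m$ and pairing with $\psi[h]$, we get
\[
 \partial_{w_m}\cE[h]=\frac{\langle\psi[h],(\partial_{w_m}H[h])\psi[h]\rangle}{\|\psi[h]\|_2^2}+O(|h|^r).
\]
The operator $\partial_{w_m}H[h]$ is multiplication by $a_me_m(y+z+n\omega)$. Applying $\partial_z^\alpha$ at $h=0$ gives \eqref{eq:F2}.
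\end{proof}

The next lemma is the transversality property on which the proof rests.

\begin{lemma}\label{lem:indep}
For every $\xi$, the distributions $T^\alpha_{y,\xi}$, with $y\in Y_\xi$ and $\alpha$ arbitrary, are linearly independent.
\end{lemma}

\begin{proof}
Suppose that a finite sum $\sum c_{i,\alpha}T^\alpha_{y_i,\xi}$ vanishes, where the $y_i$ are distinct and not all coefficients are zero. Let $\psi_i$ be the eigenfunction at $y_i$. Choose $\alpha$ of maximal length such that some $c_{i,\alpha}\ne0$. Number the points so that $|c_{1,\alpha}|=\max_i|c_{i,\alpha}|$.

Let $\varphi\in C_c^\infty(\R^d)$ be equal to $z^\alpha/\alpha!$ near $0$. We test against
\[
 W_\epsilon(z)=\epsilon^{|\alpha|}\varphi((z-y_1)/\epsilon).
\]
As $\epsilon\to0$, the derivatives of $W_\epsilon$ of order at most $|\alpha|$ stay bounded. They tend to zero pointwise, except that $\partial^\alpha W_\epsilon(y_1)=1$. The coefficients in \eqref{eq:T} decay exponentially in $n$, so dominated convergence gives
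\[
 \sum_i c_{i,\alpha}\sum_{n:\ y_i+n\omega=y_1}\psi_i(n)^2=0 .
\]
The term $i=1$ equals $c_{1,\alpha}\psi_1(0)^2$. The other terms involve distinct integers $n$, and these satisfy $|n|>J_M$ by Lemma~\ref{lem:short}. This contradicts \eqref{eq:JM}.
\end{proof}

\begin{lemma}\label{lem:ac}
For almost every $\xi$, the gradient in \eqref{eq:F1} is non-zero for almost every $y\in Y_\xi$. Consequently, for almost every $\xi$, the measure $k$ is absolutely continuous on every interval on which $V_\xi$ is localized.
\end{lemma}

\begin{proof}
Let $\alpha=(1,0,\dots,0)$. Trigonometric polynomials are dense in $C^\infty(\T^d)$. So by Lemma~\ref{lem:indep}, at each point of $Y$ we have $T^\alpha_{y,\xi}(e_m)\neq0$ for some $m$.

Fix $m$, and consider the Borel subset of $Y$ where this happens and the gradient vanishes. Fix $y$ and all coordinates of $\xi$ other than $\xi_m$, and apply Proposition~\ref{prop:whitney} with $S=\{m\}$, $r=2$. The corresponding section of our set consists of simple zeros of the $C^1$ function $u\mapsto\partial_y^\alpha F(y,u)$, so it is countable. The first statement follows by Fubini's theorem.

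A $C^1$ function maps Lebesgue measure on the set of its regular points to an absolutely continuous measure. Hence $k_M$ is absolutely continuous on each short interval, and therefore on $\R$. Now use Lemma~\ref{lem:dos}.
\end{proof}

\section{Ample Families and Interpolation}\label{sec:ample}

We need a quantitative form of Lemma~\ref{lem:indep} which remains useful when the points approach each other.

\begin{defi}
Let $F\in C^t(\T^d\times\R^S)$, $u\in\R^S$, and $z_1,\dots,z_t\in\T^d$, with repetitions allowed. We say that $F$ is \emph{ample} at $(z_1,\dots,z_t;u)$ if the linear map
\[
 \R^S\ni w\mapsto\big(\partial_y^\alpha\partial_wF(z,u)\big)_{z,\alpha}
\]
is onto. Here $\partial_w=\sum_m w_m\partial_{u_m}$, the point $z$ runs over the distinct $z_i$, and $|\alpha|$ is less than the multiplicity of $z$.
\end{defi}

We use Kergin interpolation \cite{Ker80,MM80}. Given $\mu$ nodes in an open ball $U\subset\R^d$, with repetitions allowed, there is a linear map $\cK$ from $C^{\mu-1}(U)$ to the polynomials of degree less than $\mu$, with the following properties. At each node, $\cK h$ and $h$ have the same derivatives of order less than the multiplicity of the node. The polynomial $\cK h$ depends continuously on the nodes and on $h\in C^{\mu-1}(U)$. When all nodes coincide, $\cK h$ is the Taylor polynomial.

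\begin{lemma}\label{lem:kergin}
Ampleness is an open condition on $(z_1,\dots,z_t;u)$.

Suppose that $F$ is ample on $O^{2\nu}\times B$, where $O$ and $B$ are compact. Let $u\in B$, and let $y_1,\dots,y_{\nu'}\in O$, $\nu'\le\nu$, be $\delta$-separated, with $0<\delta\le1/2$. Then the map
\[
 w\mapsto\big(\partial_wF(y_i,u),\ \nabla_y\partial_wF(y_i,u)\big)_{i\le\nu'}
\]
has a right inverse of norm at most $C\delta^{-C}$.
\end{lemma}

\begin{proof}
Suppose $F$ is ample at some point. For a nearby point, group the nodes according to which of the original distinct nodes they are close to. Send $w$ to the Kergin interpolants of $\partial_wF(\cdot,u)$, one for each group. This linear map depends continuously on the point, and at the original point it is onto. So it has a uniformly bounded right inverse on a neighborhood.

Let one group consist of distinct points $p_i$ with multiplicities $\mu_i$, and let $\mu=\sum\mu_i$. Let $\lambda_{ij}$ be the affine function which is $1$ at $p_i$, is $0$ at $p_j$, and has gradient parallel to $p_i-p_j$. Arbitrary jets of order $\mu_i-1$ at the points $p_i$ are realized by a polynomial
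\[
 \sum_iQ_i\prod_{j\ne i}\lambda_{ij}^{\mu_j},\qquad\deg Q_i<\mu_i ,
\]
whose degree is less than $\mu$. This proves openness. If the $p_i$ are $\delta$-separated, the coefficients of this polynomial are at most $C\delta^{-C}$ times the size of the jets.

For the second statement, list each $y_i$ at least twice so as to get $2\nu$ nodes, and cover $O^{2\nu}\times B$ by finitely many of the above neighborhoods.
\end{proof}

Let $F$ be given by Proposition~\ref{prop:whitney} with $r\ge t$. By \eqref{eq:F2}, ampleness of $F$ at a tuple in $Y_\xi^t$ depends only on the numbers $T^\alpha_{z,\xi}(e_m)$, $m\in S$, and not on the choice of the extension. Let $\Omega_{S,t}$ be the set of $\xi$ for which it holds at all tuples in $Y_\xi^t$. The complement of $\Omega_{S,t}$ is the projection of a Borel set, so $\Omega_{S,t}$ is measurable.

\begin{lemma}\label{lem:finiteS}
For every $t$, the sets $\Omega_{S,t}$, with $S\subset\Z^d$ finite, cover $\Omega$.
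\end{lemma}

\begin{proof}
Fix $\xi$. By Lemma~\ref{lem:indep} and the density of trigonometric polynomials, each tuple in $Y_\xi^t$ is ample for some finite $S$. For given $S$ the ample tuples form a relatively open set, by Lemma~\ref{lem:kergin}. These sets increase with $S$, and $Y_\xi^t$ is compact.
\end{proof}

\section{Values of an Ample Family along an Orbit}\label{sec:model}

No operators appear in this section. Let $f:\R\to[0,1]$ be integrable, with $L^1$ norm $\|f\|_1$. To a family of at most $N$ real numbers $\lambda_i$ we associate the function
\begin{equation}\label{eq:G}
 G_N(E)=\prod_i\big(1-f(N(\lambda_i-E))\big).
\end{equation}
All factors lie in $[0,1]$, so the change in the product is at most the sum of the changes in the factors. This gives three stability properties in $L^1(\R)$.
\begin{enumerate}
\item[(S1)] Adding or removing one number changes $G_N$ by at most $\|f\|_1/N$.
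\item[(S2)] Moving all the numbers by $o(1/N)$ changes $G_N$ by $o(1)$.
\item[(S3)] Replacing $f$ by $\tilde f$ changes $G_N$ by at most $\|f-\tilde f\|_1$.
\end{enumerate}

Assume \eqref{eq:DC} and \eqref{eq:DC2}; in particular $d\ge2$. Fix $x$ and write $y_n=x+n\omega$. Let $f$ be smooth and supported in $[-R,R]$. Fix an integer $l\ge1$ and put $\nu=2l+1$, $r=2\nu+4$. Let $F\in C^r(\T^d\times\R^S)$, let $O\subset\T^d$ be a finite union of closed dyadic cubes, and let $B\subset\R^S$ be a closed box. We assume that
\begin{equation}\label{eq:admissible}
 \nabla_yF\neq0\ \text{ on }O\times B,\qquad F\text{ is ample on }O^{2\nu}\times B .
\end{equation}
For $u\in B$, the image of Lebesgue measure on $O$ under $F(\cdot,u)$ has a density $\varrho_u$, which is bounded uniformly in $u$. Let $G_N(E,u)$ be the function \eqref{eq:G} of the numbers $F(y_n,u)$ with $1\le n\le N$, $y_n\in O$.

\begin{prop}\label{prop:model}
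For almost every $u\in B$ and every bounded interval $\Delta$,
\[
 \limsup_{N\to\infty}\Big|\int_\Delta\Big(G_N(E,u)-e^{-\varrho_u(E)\|f\|_1}\Big)\,dE\Big|\le\frac{6\|f\|_1}{l}.
\]
\end{prop}

Fix a smooth function $\zeta\ge0$ supported in the interior of $B$, and write $\EE X=\int X(u)\zeta(u)\,du$. Constants may depend on all the data above, but not on $N$ or on the energies. In this section the symbols $E_i$ denote arbitrary real numbers.

\begin{lemma}\label{lem:kernel}
Let $t\le\nu$ and $0<\delta\le1/2$. Put
\[
 \Pi=\prod_{i=1}^tNf\big(N(F(z_i,u)-E_i)\big),\qquad K(z_1,\dots,z_t)=\EE\,\Pi .
\]
If $z_1,\dots,z_t\in O$ are $\delta$-separated, then
\begin{equation}\label{eq:K}
 |K|+|\nabla K|\le C\delta^{-C}.
\end{equation}
If moreover $0<|v|\le\delta^{C_1}$, with $C_1$ a large constant, then
\begin{equation}\label{eq:close}
 \EE\Big[f\big(N(F(z_1+v,u)-E_1)\big)\,\Pi\Big]\le\frac{C\delta^{-C}}{N|v|}.
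\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi(u)=(F(z_i,u))_{i\le t}$. By Lemma~\ref{lem:kergin}, $|\nabla_u(\eta\cdot\Phi)|\ge c\delta^C|\eta|$ for $\eta\in\R^t$. Let $a=\zeta$, or $a=\zeta\,\partial_{y_j}F(z_i,\cdot)$. Integrating by parts $\nu+2$ times, we get
\begin{equation}\label{eq:nonstat}
 \Big|\int e^{i\eta\cdot\Phi(u)}a(u)\,du\Big|\le C\delta^{-C}(1+|\eta|)^{-\nu-2}.
\end{equation}
By Fourier inversion,
\[
 K=(2\pi)^{-t}\int_{\R^t}\prod_i\big(\hat f(\eta_i/N)e^{-i\eta_iE_i}\big)\ \EE\, e^{i\eta\cdot\Phi}\,d\eta .
\]
Here $|\hat f|\le\|f\|_1$, and a derivative in $z_i$ costs a factor $|\eta|$. So \eqref{eq:K} follows from \eqref{eq:nonstat}.

For \eqref{eq:close}, add to $\Phi$ the component $(F(z_1+v,u)-F(z_1,u))/|v|$. It is bounded in $C^{r-1}$, uniformly in $v$. Its gradient in $u$ differs by $O(|v|)$ from that of $\nabla_yF(z_1,u)\cdot v/|v|$. By Lemma~\ref{lem:kergin}, the differential of the enlarged map still has a right inverse of norm at most $C\delta^{-C}$, provided $C_1$ is large. So \eqref{eq:nonstat}, with $a=\zeta$, holds for the enlarged map. The image of $\zeta\,du$ under this map therefore has density at most $C\delta^{-C}$.

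The integrand in \eqref{eq:close} is at most $N^t$. It vanishes unless the enlarged map takes its value in a fixed box of volume $CN^{-t}(N|v|)^{-1}$. This gives \eqref{eq:close}.
\end{proof}

We need two arithmetic facts. First, \eqref{eq:DC} and the Erd\H{o}s--Tur\'an--Koksma inequality \cite[Ch.~2]{KN74} bound the discrepancy of $y_1,\dots,y_N$ by a negative power of $N$. Hence there is $\beta>0$ such that for every cube $c$ and every $h\in C^1(c)$,
\begin{equation}\label{eq:disc}
 \Big|\frac1N\sum_{n\le N,\ y_n\in c}h(y_n)-\int_ch\Big|\le CN^{-\beta}\|h\|_{C^1(c)} .
\end{equation}
Second, by \eqref{eq:DC2} the integers $q$ with $\|q\omega\|\le\epsilon$, among which is $0$, are at least a constant times $\epsilon^{-1/\tau}$ apart. So at most $CN\epsilon^{1/\tau}$ of them satisfy $0<|q|<N$. Summing over dyadic $\epsilon$ we get
\begin{equation}\label{eq:returns}
 \sum_{0<|q|<N,\ \|q\omega\|\le2\delta}\frac1{N\|q\omega\|}\le C\delta^{1/\tau-1}.
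\end{equation}

Let $\theta$ be a power of $2$ comparable to $N^{-\kappa}$, where $\kappa>0$ is small and will be chosen below. Divide $O$ into dyadic cubes of side $\theta$, and shrink each of them about its center to side $\theta-\theta^2$. We call the resulting cubes \emph{cells}. There are at most $\theta^{-d}$ cells, they are $\theta^2$-separated, and they cover $O$ up to measure $O(\theta)$.

For a cell $c$, put $f_n=f(N(F(y_n,u)-E))$ and
\[
 Z_c(E)=1-\prod_n(1-f_n),\qquad X_c(E)=\sum_nf_n,\qquad Q_c(E)=\sum_{n\ne n'}f_nf_{n'} ,
\]
where the indices are those $n,n'\le N$ for which $y_n,y_{n'}\in c$. Put also
\[
 \bar X_c(E)=N\int_cf\big(N(F(y,u)-E)\big)\,dy .
\]
Then $0\le Z_c\le1$ and $0\le X_c-Z_c\le Q_c$. On each cell some partial derivative of $F(\cdot,u)$ is bounded away from zero, and $\varrho_u$ is bounded. Hence
\begin{equation}\label{eq:Xbar}
 \bar X_c\le C\theta^{d-1},\qquad\sum_c\bar X_c\le C .
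\end{equation}

\begin{lemma}\label{lem:moments}
Let $\kappa$ be small enough. Let $t\le2l$, let $c_1,\dots,c_t$ be distinct cells, and write $\bar X_i=\bar X_{c_i}(E_i)$. If each $U_i$ is either $Z_{c_i}(E_i)$ or $\bar X_i$, then
\[
 \Big|\EE\prod_iU_i-\EE\prod_i\bar X_i\Big|\le C\theta^{d-1}\,\EE\prod_i\bar X_i+C\theta^{2ld+1}.
\]
\end{lemma}

\begin{proof}
Let $U_i'$ be obtained from $U_i$ by replacing $Z$ with $X$. Then $\EE\prod U_i'$ is the integral of $K$ over $c_1\times\dots\times c_t$ against a product measure. Each factor of this measure is either $N^{-1}\sum_{n\le N}\delta_{y_n}$ or Lebesgue measure. Applying \eqref{eq:disc} in one variable at a time and using \eqref{eq:K}, we get
\[
 \EE\prod U_i'=\EE\prod\bar X_i+O(\theta^{-C}N^{-\beta}).
\]
The difference $\prod U_i'-\prod U_i$ is non-negative. It is bounded by a sum of at most $t$ terms which, after renumbering, have the form $Q_{c_1}(E_1)\prod_{i\ge2}U_i'$.

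Let $\delta=\theta^{C_2}$ with $C_2$ large. Let $\varphi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Split $Q_{c_1}$ into two parts by inserting the factors $\varphi(|y_n-y_{n'}|/\delta)$ and $1-\varphi(|y_n-y_{n'}|/\delta)$.

In the first part all $t+1\le\nu$ points are $\delta$-separated. The product of the cutoff and the $(t+1)$-point kernel $K$ has $C^1$ norm at most $C\delta^{-C}$, by \eqref{eq:K}. So by \eqref{eq:disc} and \eqref{eq:Xbar} the first part contributes at most
\[
 \EE\Big[\bar X_1^2\prod_{i\ge2}\bar X_i\Big]+C\delta^{-C}N^{-\beta}
 \le C\theta^{d-1}\,\EE\prod\bar X_i+C\delta^{-C}N^{-\beta}.
\]
In the second part $n'=n+q$, where $0<|q|<N$ and $\|q\omega\|\le2\delta$. We apply \eqref{eq:close} with separation $\theta^2$ and $v=y_{n'}-y_n$, and then \eqref{eq:returns}. The contribution is at most $C\theta^{-C}\delta^{1/\tau-1}$, where the exponent $C$ does not depend on $C_2$.

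Since $\tau<1$, we can choose $C_2$ so that this is $O(\theta^{2ld+1})$. Then we choose $\kappa$ so small that the terms containing $N^{-\beta}$ are also $O(\theta^{2ld+1})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Let $\sigma_j(Z(E))$ be the $j$-th elementary symmetric function of the numbers $Z_c(E)$, and define $\sigma_j(\bar X(E))$ in the same way. For $1\le j\le l$ put
\[
 D_j(E)=\sigma_j(Z(E))-\sigma_j(\bar X(E)).
\]
There are at most $\theta^{-2ld}$ tuples of $t\le2l$ cells, and $d\ge2$. By \eqref{eq:Xbar}, the errors in Lemma~\ref{lem:moments}, summed over all these tuples, amount to $O(\theta)$.

In particular $\EE\sigma_t(Z(E))\le C$ for $t\le2l$. Since $Z_c\le1$, we have $\sigma_j(Z)^2\le C\sum_{t=j}^{2j}\sigma_t(Z)$. Therefore
\begin{equation}\label{eq:diag}
 \EE D_j(E)^2\le C .
\end{equation}
Next let $|E-E'|>C_3\theta$, with $C_3$ large. The oscillation of $F(\cdot,u)$ on a cell is $O(\theta)$, and $1/N\le\theta$. So for each $u$, no cell has a non-zero variable $Z_c$ or $\bar X_c$ at $E$ and also one at $E'$. Thus each of the four products in the expansion of $D_j(E)D_j(E')$ is a sum over tuples of $2j$ distinct cells. By Lemma~\ref{lem:moments}, their expectations agree up to $O(\theta)$. Hence $|\EE D_j(E)D_j(E')|\le C\theta$. Using \eqref{eq:diag} when $|E-E'|\le C_3\theta$, we conclude that
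\[
 \EE\Big(\int_\Delta D_j(E)\,dE\Big)^2\le C(\Delta)\,N^{-\kappa}.
\]
These bounds are summable along $N_i=i^p$, where $p>1/\kappa$ is an integer. Since $\zeta$ is arbitrary, for almost every $u\in B$ we have $\int_\Delta D_j\to0$ along $N_i$, for all $j\le l$ and all intervals $\Delta$ with rational endpoints. Fix such a $u$.

Put $A(E)=\varrho_u(E)\|f\|_1$. The sum $\sum_c\bar X_c$ is the convolution of $Nf(-N\,\cdot)$ with a density which is within $O(\theta)$ of $\varrho_u$ in $L^1$. So it tends to $A$ in $L^1(\R)$. By \eqref{eq:Xbar},
\[
 \sigma_j(\bar X)=\frac1{j!}\Big(\sum_c\bar X_c\Big)^j+O(\theta^{d-1}),
\]
and this tends to $A^j/j!$ locally in $L^1$.

By \eqref{eq:disc}, only $o(N)$ of the points $y_n\in O$ lie outside the cells. So by (S1), $G_N-\prod_c(1-Z_c)\to0$ in $L^1$. The Bonferroni inequalities give
\[
 \Big|\prod_c(1-Z_c)-\sum_{j<l}(-1)^j\sigma_j(Z)\Big|\le\sigma_l(Z).
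\]
Let $G_\infty$ be a weak-$*$ limit point of $G_{N_i}(\cdot,u)$ in $L^\infty(\R)$. Integrating the last inequality over rational intervals and passing to the limit, we find
\[
 \Big|G_\infty-\sum_{j<l}\frac{(-A)^j}{j!}\Big|\le\frac{A^l}{l!}\qquad\text{almost everywhere}.
\]
The function $e^{-A}$ satisfies the same inequality, and both functions take values in $[0,1]$. Therefore
\[
 |G_\infty-e^{-A}|\le\min\Big(1,\frac{2A^l}{l!}\Big)\le\Big(\frac2{l!}\Big)^{1/l}A\le\frac{6A}{l}.
\]
Since $\int A\le\|f\|_1$, this proves the assertion along $N_i$.

Finally, $N_{i+1}/N_i\to1$. By (S1) and (S3), $G_N-G_{N_i}\to0$ in $L^1$ for $N_i\le N<N_{i+1}$.
\end{proof}

\section{Proofs of Theorems A, B, C}

Write $y_n=x+n\omega$. In the first two lemmas we fix $M$, a short interval $I$, and the corresponding set $Y$ from Section~\ref{sec:whitney}. We also fix a smooth function $f:\R\to[0,1]$ supported in $[-R,R]$. Let $G_N^H$ be the function \eqref{eq:G} of the eigenvalues of $H_N(x)$. Let $G_N^Y$ be that of the numbers $\cE(y_n,\xi)$ with $1\le n\le N$, $y_n\in Y_\xi$.

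\begin{lemma}\label{lem:finitevolume}
Assume \eqref{eq:DC}. For almost every $(\xi,x)$,
\[
 \limsup_{N\to\infty}\|G_N^H-G_N^Y\|_{L^1(I)}\le\|f\|_1\,\big(k(I)-k_M(I)\big).
\]
\end{lemma}

\begin{proof}
Consider the $n\in[\sqrt N,N-\sqrt N]$ with $y_n\in Y_\xi$. By the ergodic theorem there are $Nk_M(I)+o(N)$ of them. Each gives an eigenfunction of $H(x)$ centered at $n$, with eigenvalue $\cE(y_n,\xi)$. These eigenfunctions have different centers, so they are orthonormal.

Let $\Psi$ be the matrix whose columns are their restrictions to $[1,N]$, and let $D$ be the diagonal matrix of their eigenvalues. With $\epsilon=\exp(-\sqrt N/(2M))$ we have, in operator norm,
\[
 \Psi^*\Psi=1+O(\epsilon),\qquad H_N\Psi=\Psi D+O(\epsilon).
\]
Replacing $\Psi$ by $\Psi(\Psi^*\Psi)^{-1/2}$, we may assume that $\Psi$ is an isometry. Put $Q=1-\Psi\Psi^*$. Then $H_N$ is within $O(\epsilon)$ of $\Psi D\Psi^*+QH_NQ$. By Weyl's inequality, the diagonal entries of $D$ can be matched with distinct eigenvalues of $H_N$, with errors $O(\epsilon)$.

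Only the eigenvalues within $R/N$ of $I$ affect $G_N^H$ on $I$. By \eqref{eq:counting} there are $Nk(I)+o(N)$ of them, and for large $N$ they include all the matched ones. Now apply (S1) and (S2).
\end{proof}

\begin{lemma}\label{lem:GY}
Assume \eqref{eq:DC} and \eqref{eq:DC2}. For almost every $(\xi,x)$, the functions $G_N^Y$ converge to $\exp(-k_M'\|f\|_1)$ in the weak-$*$ topology of $L^\infty(I)$.
\end{lemma}

\begin{proof}
Fix $l$, let $\nu,r$ be as in Section~\ref{sec:model}, and fix a finite set $S$. By Lemma~\ref{lem:finiteS}, it suffices to show that for almost every $(\xi,x)\in\Omega_{S,2\nu}\times\T^d$ and every rational interval $\Delta\subset I$,
\begin{equation}\label{eq:GY}
 \limsup_{N\to\infty}\Big|\int_\Delta\big(G_N^Y-e^{-k_M'\|f\|_1}\big)\,dE\Big|\le\frac{6\|f\|_1}{l}.
\end{equation}
After discarding a null set, we may assume that $\xi$ satisfies the first statement of Lemma~\ref{lem:ac}. We may also assume that the orbit of $x$ visits $O\triangle Y_\xi$ with frequency $\mes(O\triangle Y_\xi)$, for every finite union $O$ of dyadic cubes.

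Inequality \eqref{eq:GY} is a Borel condition on $(\xi,x)$. So by Fubini's theorem we may fix $x$ and the coordinates $\xi_m$, $m\notin S$, and prove it for almost every $u=(\xi_m)_{m\in S}$. Take $F$ from Proposition~\ref{prop:whitney}. There are countably many pairs $(O,B)$ with $B$ a rational box which satisfy \eqref{eq:admissible}. Remove the exceptional sets given by Proposition~\ref{prop:model} for all of them.

Let $u$ be one of the remaining points, and let $\epsilon>0$. Choose a compact set $Y'\subset Y_\xi$ on which $\nabla_yF(\cdot,u)\ne0$, with $\mes(Y_\xi\setminus Y')<\epsilon$. Let $O$ be the union of the dyadic cubes of a small side which meet $Y'$. Let $B$ be a small rational box containing $u$ in its interior. Since $\xi\in\Omega_{S,2\nu}$ and ampleness is an open condition, we can arrange that \eqref{eq:admissible} holds and that $\mes(O\triangle Y_\xi)<2\epsilon$.

We have $F(\cdot,u)=\cE(\cdot,\xi)$ on $Y_\xi$. Hence $\|\varrho_u-k_M'\|_{L^1(I)}\le2\epsilon$ and, by (S1),
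\[
 \limsup_{N\to\infty}\|G_N^Y-G_N(\cdot,u)\|_1\le2\epsilon\|f\|_1 .
\]
So Proposition~\ref{prop:model} gives \eqref{eq:GY} up to an error $4\epsilon\|f\|_1$. Let $\epsilon\to0$.
\end{proof}

We can now prove Theorem~\ref{thm:B}.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose a countable set of smooth, compactly supported functions $f:\R\to[0,1]$ which is $L^1$-dense among the integrable functions with values in $[0,1]$. For almost every $(\xi,x)$, Lemmas~\ref{lem:dos}, \ref{lem:ac}, \ref{lem:finitevolume} and \ref{lem:GY} hold for all these $f$, all $M$, and all short intervals.

Let $V_\xi$ be localized on $I$. Then $k$ is absolutely continuous on $I$ by Lemma~\ref{lem:ac}. Let $I'\subset I$ be a compact interval with rational endpoints, and let $G_\infty$ be a weak-$*$ limit point of $G_N^H$. Given $M$, divide $I'$ into short intervals and apply Lemmas~\ref{lem:finitevolume} and \ref{lem:GY} on each of them. Since $\|k'-k_M'\|_{L^1(I')}=k(I')-k_M(I')$, we get
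\[
 \big\|G_\infty-e^{-k'\|f\|_1}\big\|_{L^1(I')}\le2\|f\|_1\,\big(k(I')-k_M(I')\big).
\]
The right-hand side tends to zero as $M\to\infty$, by Lemma~\ref{lem:dos}. Hence $G_N^H\to\exp(-k'\|f\|_1)$ weak-$*$ on $I$. By (S3), this extends to all integrable $f$ with values in $[0,1]$.
\end{proof}

The next lemma converts such limits into statements about spacings. Let $\Gamma_N(E,t)$ be $1$ if $H_N(x)$ has no eigenvalue in $(E,E+t/N)$, and $0$ otherwise. This is $G_N^H(E)$ for $f=1_{(0,t)}$.

\begin{lemma}\label{lem:unfold}
Let $k$ be absolutely continuous on a compact interval $I$ with $k(I)>0$, and let $\gamma\in\{0,1\}$. Suppose that along some sequence of $N$ we have $\Gamma_N(\cdot,t)\to e^{-\gamma tk'}$ weak-$*$ on $I$, for every $t>0$. Then along this sequence $P_N(I,s)\to\gamma e^{-\gamma s}$ for every $s>0$.
\end{lemma}

\begin{proof}
Let $\Gamma_N^*(E,s)$ be $1$ if there is no $E_j>E$ with $k(E_j)-k(E)\le s/N$, and $0$ otherwise. The set where $k'$ exists and $0<k'<\infty$ carries the measure $k$ on $I$. Given a small $\epsilon>0$, choose on this set measurable functions $t_\pm(E)$, with countably many values, such that
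\[
 (1-2\epsilon)s\le t_-k'\le(1-\epsilon)s,\qquad(1+\epsilon)s\le t_+k'\le(1+2\epsilon)s .
\]
For each $E$ in this set and all large $N$,
\[
 \Gamma_N(E,t_+(E))\le\Gamma_N^*(E,s)\le\Gamma_N(E,t_-(E)).
\]
Integrate against $k'(E)\,dE$, use the hypothesis on each level set of $t_\pm$, and let $\epsilon\to0$. We get $\int_I\Gamma_N^*\,dk\to e^{-\gamma s}k(I)$.

The integral of $\Gamma_N^*\,dk$ over $[E_j,E_{j+1})$ equals $(s_j-s)_+/N$. By \eqref{eq:counting}, the intervals without eigenvalues which contain the endpoints of $I$ have $k$-measure $o(1)$. Therefore
\[
 \frac1N\sum_{j<N:\ E_j\in I}(s_j-s)_+\to e^{-\gamma s}k(I),\qquad s>0 .
\]
The functions on the left are convex in $s$, and the limit is differentiable. So their right derivatives converge as well, that is,
\[
 N^{-1}\#\{j<N:E_j\in I,\ s_j>s\}\to\gamma e^{-\gamma s}k(I).
\]
By \eqref{eq:counting}, $N^{-1}\#\{j:E_j\in I\}\to k(I)$, and the lemma follows.
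\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Almost every $\omega$ satisfies \eqref{eq:DC} and \eqref{eq:DC2}, and for each such $\omega$ Theorem~\ref{thm:B} holds for almost every $(\xi,x)$. For each $\xi$, Theorem~\ref{thm:BG} holds for almost every $\omega$.

Localization on a given interval is a measurable condition on $(\omega,\xi)$. Indeed, by the proof of Lemma~\ref{lem:dos} it says that the eigenfunctions from $\bigcup_M\cA_M^0$ account for all of the density of states of that interval. So by Fubini's theorem both conclusions hold for almost every $(\omega,\xi,x)$.

A compact interval on which $L>0$ lies in an open interval on which $L>0$, and $V_\xi$ is localized there. Theorem~\ref{thm:B} with $f=1_{(0,t)}$ gives the hypothesis of Lemma~\ref{lem:unfold} with $\gamma=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose $q_i\to\infty$ with $q_i\|q_i\omega\|\to0$. Then choose integers $N_i$ with $N_i/q_i\to\infty$ and $N_i\|q_i\omega\|\to0$. For each of the countably many sets $Y$ put
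\[
 \pi_i(\xi,x)=N_i^{-1}\#\{n\le N_i:y_n\in Y_\xi,\ y_{n-q_i}\notin Y_\xi\}.
\]
The mean of $\pi_i$ is $\int\mes\big(Y_\xi\setminus(Y_\xi+q_i\omega)\big)\,d\PP(\xi)$. It tends to zero, because translation is continuous in $L^1$. Passing to a diagonal subsequence, we may assume that $\pi_i\to0$ almost surely, for all $Y$.

Let $f$ be smooth and supported in $[-R,R]$. Then $G_{N_i}^Y=1$ outside the union of the intervals of radius $R/N_i$ about the points $\cE(y_n,\xi)$. We build this union by adding the intervals in increasing order of $n$. By Proposition~\ref{prop:whitney}, $\cE(\cdot,\xi)$ is Lipschitz on $Y_\xi$. So if $n>q_i$ and $y_{n-q_i}\in Y_\xi$, the $n$-th interval adds measure at most $C\|q_i\omega\|$. Otherwise it adds at most $2R/N_i$. The union therefore has measure at most
\[
 CN_i\|q_i\omega\|+2R\,(\pi_i+q_i/N_i)\to0 .
\]
Thus $1-G_{N_i}^Y\to0$ in $L^1$.

As in the proof of Theorem~\ref{thm:B}, Lemmas~\ref{lem:finitevolume} and \ref{lem:dos} and property (S3) now give $G_{N_i}^H\to1$ in $L^1(I)$, for all integrable $f$ with values in $[0,1]$. By Lemma~\ref{lem:ac}, $k$ is absolutely continuous on $I$. The conclusion follows from Lemma~\ref{lem:unfold} with $\gamma=0$.
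\end{proof}

\end{document}
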